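\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}} \newcommand{\IN}{\mathbb{N}} \newcommand{\IT}{\mathbb{T}}
\newcommand{\CF}{\mathcal{F}} \newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}} \newcommand{\CZ}{\mathcal{Z}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\Cs}{\mathrm{C}^*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

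\title[Nuclear dimension and composition series]{On the nuclear dimension of $\mathrm{C}^*$-algebras with purely infinite or $\mathcal Z$-stable subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a separable, nuclear \cstar-algebra has nuclear dimension at most one if it has a composition series in which each subquotient is strongly purely infinite, $\CZ$-stable or AF. If subquotients of decomposition rank at most $d$ are allowed, the bound is $d+1$. The proof uses Lin's theorem on almost commuting matrices to merge colors coming from an ideal and from its quotient. We also determine the nuclear dimension of all separable type~I \cstar-algebras, and show that it is at most one for every graph \cstar-algebra.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}
\noindent
Tensorial absorption forces the nuclear dimension \cite{WZ10} of a \cstar-algebra to be small, even in the absence of simplicity. Szab\'o \cite{Sz} proved that it is at most three for separable, nuclear, strongly purely infinite \cstar-algebras, that is, for the $\CO_\infty$-stable ones. Bosa, Gabe, Sims and White \cite{BGSW} lowered this to the optimal value one. For separable, nuclear, $\CZ$-stable \cstar-algebras, the bound one was obtained in \cite{CETWW, CE} in the simple case, and in the recent preprint \cite{OAI} in general.

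This settles the constant, but a single elementary subquotient puts an algebra outside the scope of all these theorems. One then has to work with extensions $0\to I\to A\to B\to 0$. Here the best general estimate has been
\[
\max\{\dimnuc I,\dimnuc B\}\leq\dimnuc A\leq\dimnuc I+\dimnuc B+1
\]
from \cite{WZ10}, which says nothing about infinite composition series. Whether the lower bound is always attained is \cite[Problem LXXXII]{STW}. It is attained for the Toeplitz and Cuntz--Toeplitz algebras \cite{BW, Easo}, and for certain essential or full extensions by the compact operators, stable Kirchberg algebras or stable AF algebras \cite{GT, ENSW, Ev}. The closest work to ours is due to Evington, Faurot and Schafhauser \cite{EFS}. For full extensions with $I$ stable, they bound $\dimnuc A$ by the maximum of $\dimnuc I+1$ and a larger variant of $\dimnuc B$, and they remove the $+1$ when $I$ is a Kirchberg algebra. They also show that graph \cstar-algebras have nuclear dimension at most two, and at most one for a class of graphs including those with Condition (K).

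In this note, we show that absorption is only needed layer by layer. Our main result \ref{main} states that if a separable, nuclear \cstar-algebra $A$ has a composition series of any length, in which each subquotient is $\CZ$-stable or has decomposition rank at most $d$, then
\[
\dimnuc A\leq d+1.
\]
For $d=0$, this extends the optimal bound one to arbitrary iterated extensions of strongly purely infinite, $\CZ$-stable and AF algebras. On the way, we prove that all separable extensions satisfy
\[
\dimnuc A\leq\max\{\dimnuc I,\dr B\}\quad\text{and}\quad\dimnuc A\leq\dimnuc I+\dimnuc B.
\]
We also prove that $\dimnuc A=\max\{\dimnuc I,\dimnuc B\}$ whenever $I$ has real rank zero, and that $\dimnuc A\leq\max\{\dimnuc I,1\}$ for unital, purely large extensions with a nuclear, $\CZ$-stable quotient. As applications, we compute the nuclear dimension of type~I algebras, show that it is $0$, $1$ or $\infty$ for algebras with finitely many ideals, and show that it is at most one for all graph \cstar-algebras. The last result solves \cite[Problem LXXXIII]{STW}. We do not settle Problem LXXXII in general; see \ref{final remark}.

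Our model is the union theorem of dimension theory, in which small sets of a fine cover are absorbed into the sets of the same color in a coarse cover, see \cite{BD}. We make the necessary cuts with Lin's theorem, which Brake and Winter \cite{BW} first used in this context. For $\CZ$-stable layers we write the identity as $\id\otimes K+\id\otimes(1-K)$, as in \cite{BBSTWW, BGSW}. We then use Voiculescu's quasidiagonality of cones, much as Szab\'o did in \cite{Sz}, to place $K$ inside a cone over $\CO_2$. The resulting purely infinite remainders from all layers fit into one color.


\section{Merging two colors}

\noindent
We fix a free ultrafilter $\omega$ on $\IN$, write $x=_\eps y$ for $\|x-y\|\leq\eps$, and denote the unitization of $I$ by $\tilde I$. Order zero maps are c.p., but need not be contractive. We freely use their structure theory and functional calculus \cite{WZ09}. In particular, on unital domains they are characterized among c.p.\ maps by $\phi(x)\phi(y)=\phi(1)\phi(xy)$. On a fixed finite-dimensional domain, order zero maps lift along quotient maps, and approximately order zero maps are close to order zero maps \cite{Lor, KW}. We also use the Choi--Effros lifting theorem and the permanence properties of $\dimnuc$ and $\dr$ from \cite{WZ10, KW}.

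Throughout this section, $A$ is a separable, unital, nuclear \cstar-algebra.

\begin{defi}
Let $E$ be a unital \cstar-algebra. A c.p.\ map $A\to E_\omega$ is \emph{1-colored} if it is represented by a bounded sequence $\chi_n\theta_n$, where $G_n$ is finite-dimensional, $\theta_n:A\to G_n$ is c.p., and $\chi_n:G_n\to E$ has order zero.
\end{defi}

After discarding and rescaling matrix blocks, we may assume that $\chi_n$ has norm one on each block. Then $\chi_n$ is isometric and $\|\theta_n\|=\|\chi_n\theta_n\|$. We call this \emph{normalizing}. The 1-colored maps are closed under unitary conjugation and, by a diagonal argument, under point-norm limits. The next lemma is a variant of \cite[2.5]{WZ10}; compare \cite{BGSW, EFS}.

\begin{lemma} \label{orthogonal}
\begin{enumerate}
\item If $\Phi_1,\Phi_2:A\to E_\omega$ are 1-colored and $\Phi_1(1)\Phi_2(1)=0$, then $\Phi_1+\Phi_2$ is 1-colored.
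\item If $\Phi\oplus 0:A\to M_2(E)_\omega$ is 1-colored, then so is $\Phi:A\to E_\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Psi=\chi\theta$ be 1-colored, and let $p$ be represented by the spectral projections of $\theta_n(1)$ for $[\eps,\infty)$. Then $\chi(p)\leq\eps^{-1}\Psi(1)$ and $\|\theta-p\theta(\cdot)p\|\leq2(\eps\|\theta\|)^{1/2}$. So we may assume that $\chi_1(1)\chi_2(1)=0$ in (1), and that $\chi(1)$ lies in the upper left corner in (2).

By \cite[3.6]{KW}, if $\chi$ is a c.p.c.\ order zero map on a finite-dimensional algebra and $h$ is a positive contraction with $\|(1-h)\chi(1)\|\leq\eta\leq1/16$, then $\chi$ is within $8\eta^{1/2}$, on positive contractions, of an order zero map into the hereditary subalgebra generated by $h$. Taking $h=1\oplus0$ proves (2). For (1), take $h=(1-\eps^{-1}\chi_{1,n}(1))_+$. After a perturbation tending to zero along $\omega$, the range of $\chi_{2,n}$ is orthogonal to that of $(\chi_{1,n}-\eps)_+$. The direct sum of these two maps has order zero, and $\eps$ was arbitrary.
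\end{proof}

\begin{defi} \label{color}
Let $A\subset D\subset A_\omega$ be a separable \cstar-subalgebra. An element $c\in A_\omega\cap D'$ is a \emph{color for $D$} if there are an ultraproduct $G=\prod_\omega G_n$ of finite-dimensional \cstar-algebras, a map $\chi:G\to A_\omega$ induced by isometric order zero maps $G_n\to A$, and a c.p.\ map $\theta:D\to G$, such that $\chi\theta(x)=cx$ for all $x\in D$.
\end{defi}

Note that $\chi\theta'$ is 1-colored for every c.p.\ map $\theta':A\to G$. In particular, $a\mapsto c\,\Xi(a)$ is 1-colored for every c.p.\ map $\Xi:A\to D$.

\begin{lemma} \label{module}
\begin{enumerate}
\item In \ref{color}, the map $\theta$ has order zero, and
\begin{equation} \label{eq:module}
\chi(g\theta(x))\,y=\chi(g\theta(xy))\quad\text{for all}~g\in G,\ x,y\in D.
\end{equation}
\item Let $\Phi_0,\dots,\Phi_m:D\to A_\omega$ be c.p.\ maps whose sum is multiplication by an element of $A_\omega\cap D'$. Then each $\Phi_j$ is multiplication by $\Phi_j(1)\in A_\omega\cap D'$.
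\end{enumerate}
\end{lemma}
\begin{proof}
(1) Multiplication by $\chi(1)$ is injective on $\overline{\chi(1)A_\omega}$, which contains $\chi(G)$. So \eqref{eq:module} follows from
\[
\chi(1)\chi(g\theta(x))y=\chi(g)\,cxy=\chi(1)\chi(g\theta(xy)).
\]
If $xy=0$, then $\chi(1)\chi(\theta(x)\theta(y))=c^2xy=0$, and hence $\theta(x)\theta(y)=0$.

(2) Represent $A_\omega$ faithfully and take Stinespring dilations $\Phi_j=V_j^*\pi_j(\cdot)V_j$. For $x\in D$, expanding the sum $\sum_j(\pi_j(x)V_j-V_jx)^*(\pi_j(x)V_j-V_jx)$ gives zero. Thus $\pi_j(x)V_j=V_jx$, and the claim follows.
\end{proof}

Lin's theorem \cite{Lin} says that almost commuting self-adjoint contractions in a matrix algebra are close to commuting ones, uniformly in the matrix size. It enters in the following way:

\begin{lemma} \label{cut}
Let $G=\prod_\omega G_n$ with $G_n$ finite-dimensional, let $F$ be finite-dimensional, and let $X\subset\mathbb R$ be compact. Let $\mu:C(X)\otimes F\to G$ have order zero. Then there is a projection $p\in G$ commuting with the range of $\mu$ such that
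\[
p\,\mu(f\otimes x)=\begin{cases}\mu(f\otimes x)&\text{if $f$ vanishes on $X\cap[0,\infty)$},\\ 0&\text{if $f$ vanishes on $X\cap(-\infty,0]$}.\end{cases}
\]
\end{lemma}
\begin{proof}
We may assume that $\mu$ is contractive. Put $u=\mu(1\otimes1)$ and $v=\mu(\id_X\otimes1)$. Lift $\mu(1\otimes\cdot)$ to order zero maps $F\to G_n$. Their supporting $*$-homomorphisms $\pi_n:F\to G_n$ induce $\pi:F\to G$ with $\mu(1\otimes x)=u\pi(x)=\pi(x)u$. The element $\mu(f\otimes1)\pi(x)-\mu(f\otimes x)$ lies in $\overline{Gu}$ and is annihilated by $u$ on the right, so it is zero. Taking adjoints as well, we get
\[
\mu(f\otimes x)=\mu(f\otimes1)\pi(x)=\pi(x)\mu(f\otimes1).
\]
Thus $u$ and $v$ are commuting self-adjoint elements of $G\cap\pi(F)'$. By averaging over the unitary group of $F$, this algebra equals $\prod_\omega(G_n\cap\pi_n(F)')$. By Lin's theorem, $u$ and $v$ are represented by commuting self-adjoint elements $u_n,v_n\in G_n\cap\pi_n(F)'$.

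Let $p$ be represented by the spectral projections of $v_n$ for $(-\infty,0)$. It commutes with $u$, $v$ and $\pi(F)$, and $pv_+=0=(1-p)v_-$. Consider the $*$-homomorphism $C_0((0,1]\times X)\to G$ associated with $\mu(\cdot\otimes1)$. It sends $sf(\xi)$ to $\mu(f\otimes1)$, and its domain is generated by $s$ and $s\xi$. Hence $p$ commutes with the range of $\mu$. If $f$ vanishes on $X\cap(-\infty,0]$, then $sf(\xi)$ lies in the ideal generated by $s\xi_+$, so $p\mu(f\otimes1)=0$. The other case is symmetric.
\end{proof}

All our estimates in Section 3 come from the next statement.

\begin{prop} \label{merge}
Let $c$ be a color for $D$. Let $F$ be finite-dimensional, $\psi:A\to F$ a c.p.\ map, and $\phi:F\to D$ an order zero map. Let $w\in D$ be self-adjoint and commute with $\phi(F)$. Let $e_0\in\Cs(w_-)$, $e_1\in\Cs(1,w)$ and $e_2\in\Cs(w_+)$ be positive. Then the map
\[
A\to A_\omega,\quad a\mapsto e_0\,\phi\psi(a)+c\big(e_1\,\phi\psi(a)+e_2ae_2\big)
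\]
is 1-colored.
\end{prop}
\begin{proof}
Take $G,\chi,\theta$ as in \ref{color}. Apply \ref{cut} to the order zero map $\mu(f\otimes x)=\theta(f(w)\phi(x))$, where $X$ is the spectrum of $w$. The map in question equals $\Lambda\psi+\Psi$, where
\begin{align*}
\Lambda(x)&=e_0\phi(x)+\chi\big(p\,\theta(e_1\phi(x))\big),\\
\Psi(a)&=\chi\big((1-p)\,\theta(e_1\phi\psi(a))+\theta(e_2ae_2)\big).
\end{align*}
Both maps are c.p., and $\Psi$ is 1-colored. The two summands of $\Lambda$ have order zero. For orthogonal $x,y\in F_+$, \eqref{eq:module} gives
\[
\chi\big(p\,\theta(e_1\phi(x))\big)\,e_0\phi(y)=\chi\big(p\,\theta(e_0e_1\phi(x)\phi(y))\big)=0.
\]
So $\Lambda$ has order zero, and $\Lambda\psi$ is 1-colored.

By \ref{orthogonal}, it remains to see that $\Lambda(1)\perp\Psi(1)$. Put $g=\theta(e_1\phi(1))$, so that $\Lambda(1)=e_0\phi(1)+\chi(pg)$ and $\Psi(1)=\chi((1-p)g)+ce_2^2$. We have $e_0\phi(1)\perp ce_2^2$ and $\chi(pg)\perp\chi((1-p)g)$. Finally, \eqref{eq:module} and the choice of $p$ give
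\[
\chi((1-p)g)\,e_0=\chi\big((1-p)\theta(e_0e_1\phi(1))\big)=0,\qquad
\chi(pg)\,e_2=\chi\big(p\,\theta(e_1e_2\phi(1))\big)=0. \qedhere
\]
\end{proof}


\section{Purely infinite remainders}

\noindent
We first need to know that $\id\otimes K$ is 1-colored when $K\in\CZ$ has full spectrum. Statements of this kind occur within the proofs in \cite{BBSTWW, BGSW, OAI}. We derive the one we need from the bound on nuclear dimension alone.

\begin{lemma} \label{matrices}
Let $L\geq2$, $N=L^2$ and $\Delta=\diag(0,\frac1L,\frac2L,\dots,\frac{L-1}{L},1,\dots,1)\in M_N$. For every $\eta>0$, there are a unitary $u\in C([0,1],M_N)$ and continuous functions $f_1,\dots,f_N:[0,1]\to[0,1]$ such that $u\diag(f_1,\dots,f_N)u^*=_{1/L}\Delta$, and every $f_i$ has a zero in each subinterval of length $\eta$.
\end{lemma}
\begin{proof}
Start with $u=1$ and $\diag(f_i)=\Delta$. Two values $f_i,f_j$ differing by at most $1/L$ can be exchanged as follows. Move both linearly to their mean, rotate the two corresponding columns of $u$ into each other, and move the values on to their exchanged positions. The error stays at most $1/L$. Such exchanges generate all permutations, so there is a path along which every $f_i$ takes the value $0$. Repeat this often enough and reparametrize.
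\end{proof}

\begin{prop} \label{K}
Let $B$ be separable and unital with $\dimnuc B\leq1$. Let $K\in\CZ$ be a positive element with spectrum $[0,1]$. Then the map $B\to(B\otimes\CZ)_\omega$, $b\mapsto b\otimes K$, is 1-colored.
\end{prop}
\begin{proof}
By \ref{module}(2), there are colors $c_0,c_1$ for $B$ with $c_0+c_1=1$. Fix $L$, $N$ and $\Delta$ as in \ref{matrices}.

\emph{Step 1.} Let $c\in\{c_0,c_1\}$, and let $f\in C_0((0,1])$ be a positive contraction. We claim that $b\mapsto f(c)b\otimes\Delta$ is within $3/L$, in norm, of a 1-colored map $\Phi$ with $\Phi(1)\leq f(c)\otimes1_N$.

Take $\chi,\theta$ as in \ref{color} and put $\rho=\chi(1)$. There is a $*$-homomorphism $T:C_0((0,1]^2)\otimes B\to B_\omega$ with $T(g\otimes g'\otimes b)=g(\chi)\big(g'(\theta)(b)\big)$. With coordinates $(s,t)$ on the square, $\rho$ acts on the range of $T$ as multiplication by $s$, and $f(c)b=T(f(st)\otimes b)$.

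Choose $\eta$ such that $|f(st)-f(s't)|\leq1/L$ for $|s-s'|\leq2\eta$, and apply \ref{matrices}. Each $f_i$ is a finite sum of pairwise orthogonal positive functions $g_{il}$ with supports of diameter at most $2\eta$. Pick $s_{il}$ in the support of $g_{il}$, and put $g_{il}'(t)=(f(s_{il}t)-1/L)_+$. On that support we have $0\leq f(st)-g'_{il}(t)\leq2/L$. In particular $g'_{il}=0$ if $g_{il}(0)\neq0$, and we omit these terms. The map
\[
\Phi(b)=u(\rho)\Big(\sum_{i,l}g_{il}(\chi)\big(g'_{il}(\theta)(b)\big)\otimes e_{ii}\Big)u(\rho)^*
\]
is 1-colored by \ref{orthogonal}. Since $u(\rho)$ commutes with $f(c)b\otimes1_N$, it has the claimed properties.

\emph{Step 2.} Apply \ref{matrices} with $\eta=1$. Up to $1/L$ and conjugation by $u(c_0)\otimes 1_N$, the map $b\mapsto b\otimes\Delta\otimes\Delta$ equals $b\mapsto\sum_if_i(c_0)b\otimes e_{ii}\otimes\Delta$. As $f_i$ has a zero, we can write $f_i(c_0)$ as an orthogonal sum $f_i'(c_0)+f_i''(c_1)$ with positive contractions $f_i',f_i''\in C_0((0,1])$. By Step 1 and \ref{orthogonal}, the map $b\mapsto b\otimes\Delta\otimes\Delta$ is within $4/L$ of a 1-colored map.

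\emph{Step 3.} Let $\tau$ be the trace of $\CZ$. Choose a c.p.c.\ order zero map $\zeta:M_N\otimes M_N\to\CZ$ with $\tau(\zeta(1))\geq1-1/L$, see \cite{Ror}. Put $K_L=\zeta(\Delta\otimes\Delta)\otimes K\in\CZ\otimes\CZ\cong\CZ$. Then $b\mapsto b\otimes K_L$ is within $4/L$ of a 1-colored map. Since $\tau(\zeta(\Delta\otimes\Delta))\to1$, the spectral measures of $K_L$ converge weakly to that of $K$, which has support $[0,1]$. Given $r>0$, strict comparison in $\CZ$ therefore gives
\[
(K_L-t-r)_+\precsim(K-t)_+\quad\text{and}\quad(K-t-r)_+\precsim(K_L-t)_+\quad\text{for all}~t>0,
\]
once $L$ is large. In a \cstar-algebra of stable rank one, such as $\CZ$, these relations imply that the two unitary orbits are at distance at most $8r$ \cite{CiE}. Letting $r\to0$ finishes the proof.
\end{proof}

From now on we identify $\CO_2$ with $\CO_2\otimes\CZ$. We fix $k=1\otimes K\in\CO_2$, where $K\in\CZ$ is positive with spectrum $[0,1]$.

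\begin{defi} \label{delta}
Let $I$ be separable and nuclear. Let $\delta(I)$ be the least $m\geq 0$ with the following property. For all finite $\CF\subset I$ and $\CG\subset\CO_2$ and all $\eps>0$, there are finite-dimensional algebras $G_0,\dots,G_m$, c.p.\ maps $\theta_j:I\to G_j$, order zero maps $\chi_j:G_j\to\tilde I$, and a c.p.c.\ map $\gamma:\CO_2\to\tilde I$ such that
\[
a=_\eps\sum_{j=0}^m\chi_j\theta_j(a)+\gamma(k)a,\qquad\gamma(z)a=_\eps a\gamma(z),\qquad\gamma(z)\gamma(z')=_\eps\gamma(1)\gamma(zz')
\]
for all $a\in\CF$ and $z,z'\in\CG$. If there is no such $m$, we put $\delta(I)=\infty$.
\end{defi}

\begin{prop} \label{delta facts}
Let $I$ be separable and nuclear.
\begin{enumerate}
\item $\dimnuc I\leq m$ if and only if the approximations in \ref{delta} exist with $\gamma=0$.
\item $\delta(I)\leq\dimnuc I\leq\delta(I)+1$.
\item If $I$ is the closure of an increasing union of ideals $I_\alpha$, then $\delta(I)\leq\sup_\alpha\delta(I_\alpha)$.
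\item If $I$ is $\CZ$-stable and $\dimnuc I\leq1$, then $\delta(I)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Only the `if' part needs proof. Choose a positive contraction $e\in I$ with $eae\approx a$ on $\CF$. Take approximations for $e\CF e\cup\{e^2\}$, and replace $\theta_j$ by $\theta_j(e\cdot e)$. Cut $\chi_j$ down by a quasicentral approximate unit and perturb it to an order zero map into $I$. After normalizing, $\theta_j$ has norm at most $\|\chi_j\theta_j(e^2)\|$, which exceeds one by arbitrarily little.

(2) A sequence of better and better approximations induces a c.p.c.\ order zero map $\gamma:\CO_2\to\tilde I_\omega\cap I'$. The map $a\mapsto\gamma(k)a$ is the composition of $a\mapsto a\otimes k$ with the order zero map $\tilde I\otimes\CO_2\to\tilde I_\omega$, $a\otimes z\mapsto a\gamma(z)$. We have $\dimnuc(\tilde I\otimes\CO_2)\leq1$ by \cite[Theorem A]{BGSW}. So \ref{K} shows that $a\mapsto\gamma(k)a$ is 1-colored, and (1) applies.

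(3) Choose a positive contraction $e$ in some $I_\alpha$ with $eae\approx a$ on $\CF$. Take approximations for $e\CF e\subset I_\alpha$, and use the maps $\theta_j(e\cdot e)$.

(4) By \cite{Voi}, the cone over $\CO_2$ embeds into an ultraproduct of matrix algebras. Composing with isometric order zero maps from these matrix algebras into $\CZ$, we get an isometric order zero map $\CO_2\to\CZ_\omega$. Lift it to c.p.c.\ maps $\gamma_n:\CO_2\to\CZ$. The image of $k$ has $0$ and $1$ in its spectrum, and $\CZ$ has no non-trivial projections. So $\gamma_n(k)$ is asymptotically equal to a positive element $K_n$ with spectrum $[0,1]$.

Fix $n$ suitably large along $\omega$. By \ref{K} for $\tilde I$, we have $a\otimes(1-K_n)\approx\chi\theta(a)$ on $\CF$, where $\chi$ is an order zero map from a finite-dimensional algebra into $\tilde I\otimes\CZ$. As in (1), we may arrange that $\chi$ maps into $I\otimes\CZ$. Choose a $*$-homomorphism $\beta:I\otimes\CZ\to I$ with $\beta(a\otimes1)\approx a$ on $\CF$, and a positive contraction $e\in I$ with $ea\approx a\approx ae$ on $\CF$. Then $\theta$, $\beta\chi$ and $\gamma(z)=\beta(e\otimes\gamma_n(z))$ are as required.
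\end{proof}

Unlike ordinary colors, two commuting remainders can always be combined:

\begin{lemma} \label{remainders}
Let $\gamma_1,\gamma_2$ be c.p.c.\ order zero maps on $\CO_2$ with commuting ranges, and let $x=\gamma_1(k)+\gamma_2(k)-\gamma_1(k)\gamma_2(k)$. For every $\eps>0$, there is a c.p.c.\ order zero map $\gamma:\CO_2\to\Cs(\gamma_1(\CO_2),\gamma_2(\CO_2))$ with $\gamma(k)=_\eps x$.
\end{lemma}
\begin{proof}
It suffices to treat the universal case. Let $T$ be the unitized cone over $\CO_2$. Then $\gamma_1,\gamma_2$ generate the kernel $C$ of the character of $T\otimes T$. This is an extension of $\CO_2$-stable algebras, so it is $\CO_2$-stable by \cite[4.3]{TW}. Hence there is a $*$-homomorphism $\beta:C\otimes\CO_2\to C$ with $\beta(x\otimes1)=_{\eps/2}x$.

The algebra $E=T\otimes T\otimes\CO_2$ is a continuous field over $[0,1]^2$ with simple fibres. In the fibre over $(s,t)$, both $x\otimes1$ and $x\otimes k$ have spectrum $[0,s+t-st]$. So $f(x\otimes1)$ and $f(x\otimes k)$ generate the same ideal for every $f\in C([0,1])$. By \cite[3.23]{Gabe}, two unital nuclear $*$-homomorphisms from a separable exact algebra into an $\CO_2$-stable algebra are approximately unitarily equivalent if they induce the same map on ideal lattices. Thus $u(x\otimes k)u^*=_{\eps/2}x\otimes1$ for some unitary $u\in E$. Put $\gamma(z)=\beta(u(x\otimes z)u^*)$.
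\end{proof}


\section{Nuclear dimension estimates for extensions}

\noindent
In this section, $I$ is an ideal in a separable, nuclear \cstar-algebra $A$, and $a\mapsto\dot a$ is the quotient map onto $B=A/I$. In the proofs, we adjoin a unit to $A$ and $B$ if $A$ has none. This changes neither $\dimnuc$ nor $\dr$, and \ref{delta} allows maps into the unitization. Maps defined on $B$ are also regarded as maps on $A$.

\begin{lemma} \label{fine}
Let $A$ be unital and $\delta(I)\leq m$. Let $A\subset D\subset A_\omega$ be a separable \cstar-subalgebra, and let $g\in I_\omega$ be a positive contraction in the center of $D$. Then
\[
g=c_0+\dots+c_m+\gamma(k)
\]
for colors $c_j$ for $D$ and a c.p.c.\ order zero map $\gamma:\CO_2\to A_\omega\cap D'$. If $\dimnuc I\leq m$, we may take $\gamma=0$. If moreover $I$ has real rank zero, we may take the maps $\chi$ belonging to the $c_j$ to be $*$-homomorphisms.
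\end{lemma}
\begin{proof}
Represent $g$ by positive contractions $g_n\in I$. Represent a dense sequence $1=x^{(1)},x^{(2)},\dots$ in $D$ by sequences $(x^{(i)}_n)_n$. For each $n$, take approximations $\theta_{j,n},\chi_{j,n},\gamma_n$ as in \ref{delta}, with tolerance $1/n$, for the elements $g_n^{1/2}x_n^{(i)}g_n^{1/2}$ with $i\leq n$ and the first $n$ members of a dense sequence in $\CO_2$. Regard $\chi_{j,n}$ and $\gamma_n$ as maps into $A$, and normalize.

The maps $\theta_{j,n}(g_n^{1/2}\cdot g_n^{1/2})$ on $A$ are then uniformly bounded, so they induce c.p.\ maps $\theta_j$ on $D$. The $\gamma_n$ induce an order zero map $\gamma'$ whose range commutes with $gD$. Hence $\gamma=g\gamma'$ has order zero and commutes with $D$. We have $\sum_j\chi_j\theta_j(x)=(g-\gamma(k))x$ on $D$, and \ref{module}(2) applies.

Suppose that $I$ has real rank zero. For an order zero map $\chi$ from a finite-dimensional algebra into $I$, approximate each $\chi(e_{11})$ by a positive element of finite spectrum in its hereditary subalgebra. This shows that $\chi$ is close in norm to a c.p.\ map followed by an embedding of a finite-dimensional algebra into $I$, which gives the last claim.
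\end{proof}

For the rest of this section, let $h\in I_\omega\cap A'$ be a positive contraction acting as a unit on $I$, and put $D=\Cs(A,h)$. If $f:[0,1]\to[0,1]$ is continuous and $f(1)=0$, then $\|f(h)a\|\leq\|\dot a\|$ for all $a\in A$.

\begin{theorem} \label{dr}
We have
\[
\dimnuc A\leq\max\{\dimnuc I,\dr B\}\quad\text{and}\quad\delta(A)\leq\max\{\delta(I),\dr B\}.
\]
\end{theorem}
\begin{proof}
Let $m$ be the maximum in question. Let $\CF\subset A$ be a finite set of positive contractions, and let $0<\eps<1$. Choose $\eta>0$ with $\eta+\sqrt{3\eta}\leq\eps^2$. There are c.p.c.\ maps $\psi=\bigoplus_j\psi_j:B\to\bigoplus_{j=0}^mF_j$ and $\phi=\sum_j\phi_j:\bigoplus_jF_j\to B$, with $F_j$ finite-dimensional and $\phi_j$ of order zero, such that $\phi\psi$ is within $\eta$ of the identity on $\dot a$ and $\dot a^2$ for $a\in\CF$.

The Schwarz inequality gives $0\leq\phi(\psi(a)^2)-\phi\psi(a)^2\leq3\eta$. Since $\phi$ is contractive, it follows that $\|\phi(x\psi(a))-\phi(x)\phi\psi(a)\|\leq\sqrt{3\eta}\|x\|$ for all $x$. With $x=1_{F_j}$, we get $\phi_j(1)\dot a=_{\eps^2}\phi_j\psi_j(a)$. Lift $\phi_j$ to a c.p.c.\ order zero map into $A$, and let $\lambda_j:F_j\to D$ be its product with $1-h$. Apply \ref{fine} to $h$. For $a\in\CF$, we obtain
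\[
\lambda_j(1)a=_{\eps^2}\lambda_j\psi_j(a)\quad\text{and}\quad a=_\eta\sum_{j=0}^m\big(\lambda_j\psi_j(a)+c_ja\big)+\gamma(k)a.
\]

Fix $j$ and drop it from the notation. Put $r=\lambda(1)$ and $g(s)=\min\{s/\eps,1\}$. As $g(s)/s\leq1/\eps$, both $g(r)a$ and its adjoint $ag(r)$ are within $\eps$ of $g(\lambda)\psi(a)$. With
\[
e_0=(r-\eps)_+,\qquad e_1=2-g(r),\qquad e_2=1-g(r),
\]
we therefore have
\[
\lambda\psi(a)=_\eps e_0\,g(\lambda)\psi(a)\quad\text{and}\quad a=_{3\eps}e_1\,g(\lambda)\psi(a)+e_2ae_2.
\]
Now apply \ref{merge} to the order zero map $g(\lambda)$ and $w=\eps-r$. It shows that $a\mapsto\lambda\psi(a)+ca$ is within $4\eps$ on $\CF$ of a 1-colored map. Passing to representing sequences proves the second estimate. For the first, take $\gamma=0$ and use \ref{delta facts}(1).
\end{proof}

\begin{theorem} \label{rr0}
If $I$ has real rank zero, then $\dimnuc A=\max\{\dimnuc I,\dimnuc B\}$.
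\end{theorem}
\begin{proof}
Let $m$ be the maximum. Lift nuclear dimension approximations for $B$ and apply \ref{fine} as above. This gives $a\approx\sum_{j=0}^m(\lambda_j\psi_j(a)+c_ja)$ on a given finite set. Fix $j$ and drop it from the notation. As $\chi$ is a $*$-homomorphism, $\chi(G)$ is a \cstar-algebra containing $cD$. With $g(s)=\min\{s/\eps,1\}$, it thus contains $g(c)\Cs(D,c)$. So $g(c)$ is a color for $\Cs(D,c)$.

Apply \ref{merge} to this color, with $w=c-\eps$, $e_0=1-g(c)$, $e_1=1$ and $e_2=(c-\eps)_+^{1/2}$. We find that $a\mapsto\lambda\psi(a)+(c-\eps)_+a$ is 1-colored. Let $\eps\to0$.
\end{proof}

\begin{theorem} \label{sum}
We have $\dimnuc A\leq\dimnuc I+\dimnuc B$. If $\delta(B)=0$, then $\delta(A)\leq\delta(I)$.
\end{theorem}
\begin{proof}
Let $m=\dimnuc I$ for the first claim and $m=\delta(I)$ for the second. Let $\CF$ be a finite subset of the original algebra $A$. Lifting approximations for $B$, we get $\dot a\approx(\phi\psi(a)+R(a))^{\textstyle\cdot}$ on $\CF$. Here $\psi$ is a c.p.\ map from $A$ to a finite-dimensional algebra $F$, and $\phi:F\to A$ has order zero. For the first claim, $R$ is a sum of $\dimnuc B$ further maps of this form. For the second, $R(a)=\gamma_B(k)a$, where $\gamma_B:\CO_2\to A$ is a c.p.c.\ lift of the map in \ref{delta}.

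Put $h_1=\min\{2h,1\}$, $h_2=(2h-1)_+$ and $\Xi(a)=(1-h_2)\phi\psi(a)+h_2a$. Then $a\approx\Xi(a)+(1-h_2)R(a)$ on $\CF$, and $(1-h_1)\Xi=(1-h_1)\phi\psi$. Applying \ref{fine} to $h_1$, we get
\[
a\approx\big[(1-h_1)\phi\psi(a)+c_0\Xi(a)\big]+\sum_{j=1}^mc_j\Xi(a)+\gamma(k)\Xi(a)+(1-h_2)R(a).
\]
The term in brackets is 1-colored by \ref{merge}, with $w=2h-1$, $e_0=1-h_1$, $e_1=1-h_2$ and $e_2=h_2^{1/2}$. The maps $c_j\Xi$ are 1-colored as well. For the first claim, we have $\gamma=0$ and count $m+1+\dimnuc B$ colors.

For the second claim, put $\gamma_1=(1-h_2)\gamma_B$ and $\gamma_2=\gamma$. These maps have commuting ranges, and $\Xi(a)\approx a-\gamma_1(k)a$ on $\CF$. So the last two terms above add up approximately to $xa$, where $x=\gamma_1(k)+\gamma_2(k)-\gamma_1(k)\gamma_2(k)$. Now use better and better approximations for $B$, and pass to a diagonal sequence. Then $\gamma_1$ and $\gamma_2$ become c.p.c.\ order zero maps into $A_\omega$ that commute with each other and with $\CF$. Moreover, for $a\in\CF$ the element $a-xa$ is represented by a sequence $\sum_{j=0}^m\chi_{j,n}\theta_{j,n}(a)$, with maps as in \ref{delta}. By \ref{remainders}, $x$ is arbitrarily close to $\gamma'(k)$ for a c.p.c.\ order zero map $\gamma'$ commuting with $\CF$. Lifting $\gamma'$ and choosing a suitable $n$ gives $\delta(A)\leq m$.
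\end{proof}


\section{Purely large extensions}

\noindent
When the extension has enough room, a $\CZ$-stable quotient costs no additional color. As in \cite{Easo, Ev, EFS}, we show this by conjugating one order zero map onto another. In contrast to \cite[Theorem D]{EFS}, our maps do not vanish on the ideal.

In this section, $A$ is separable, unital and nuclear, and $B=A/I$. We assume:
\begin{itemize}
\item[(L)] There is a projection $P\in A$ with $1-P\in I$ such that $y\precsim a$ for all $y\in(PIP)_+$ and all $a\in A_+\setminus I$.
\end{itemize}
This holds with $P=1$ for the purely large extensions of Elliott and Kucerovsky \cite{EK}, and the following lemma is their argument.

\begin{lemma} \label{absorb}
Let $\Phi:B\to PIP$ be c.p., $\CF\subset A$ finite and $\eps>0$. Then there is $v\in I$ with $v^*av=_\eps\Phi(\dot a)$ for all $a\in\CF$.
\end{lemma}
\begin{proof}
The maps with this property are closed under point-norm limits. They are also closed under sums. Indeed, given $v_1$, we may choose $v_2$ so that $v_1^*av_2$ is small for $a\in\CF\cup\CF^*$, because $a^*v_1v_1^*a\in I$. By nuclearity and the Krein--Milman theorem, it thus suffices to treat
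\[
\Phi(\dot a)=\sum_{i,j}\sigma(x_i^*ax_j)\,y_i^*y_j,
\]
where $\sigma$ is a pure state of $A$ vanishing on $I$, $x_j\in A$ and $y_j\in PIP$.

By excision \cite{AAP}, there is a positive contraction $e\in A$ with $\sigma(e)=1$ such that $ex_i^*ax_je$ is as close as we like to $\sigma(x_i^*ax_j)e^2$ for $a\in\CF$. Let $y\in PIP$ be a positive contraction with $yy_j\approx y_j$. Since $(e^2-\frac12)_+\notin I$, (L) yields $w\in A$ with $\|w\|\leq2$ and $w^*e^2w\approx y$. Take $v=\sum_jx_jewy_j$.
\end{proof}

\begin{theorem} \label{large}
Assume \textup{(L)}, and let $B$ be $\CZ$-stable with $\dimnuc B\leq1$. Then $\dimnuc A\leq\max\{\dimnuc I,1\}$.
\end{theorem}
\begin{proof}
Let $m$ be the maximum. Choose isomorphisms $\beta_n:B\otimes\CZ\to B$ with $\beta_n(b\otimes1)\to b$. Choose positive contractions $\kappa_n\in A$ lifting $\beta_n(1\otimes K)$, and put $\kappa=(\kappa_n)\in A_\omega$. For each $n$, use \ref{K} to approximate the maps $\beta_n(\cdot\otimes K)$ and $\beta_n(\cdot\otimes(1-K))$ with one color each, and lift the order zero maps to $A$. Then choose $h_n$ far enough out in a quasicentral approximate unit of $I$, and put
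\[
h=(h_n),\qquad g_i=\min\{(8h-i)_+,1\}\quad\text{for}~i=0,\dots,7.
\]
In this way we can arrange the following: $h$ commutes with $A$ and $\kappa$; it acts as a unit on $I$; $(1-h)\kappa$ commutes with $A$; and the maps $a\mapsto(1-g_3)\kappa a$ and $a\mapsto(1-g_3)(1-\kappa)a$ are 1-colored.

By \ref{fine}, we have $g_4=c_0+\dots+c_m$ with colors for $\Cs(A,h,\kappa)$. So
\[
1=\big(c_0+(1-g_4)\kappa\big)+\big(c_1+(1-g_4)(1-\kappa)\big)+c_2+\dots+c_m.
\]
By symmetry, it suffices to show that multiplication by $x_1=c_0+(1-g_4)\kappa$ is 1-colored. Multiplication by $x_0=c_0+(1-g_3)\kappa$ is 1-colored by \ref{orthogonal}(1). In view of \ref{orthogonal}(2), it is thus enough to show that $x_0\oplus0\approx_{\mathrm u}x_1\oplus0$, meaning approximate unitary equivalence in $M_2(A_\omega\cap A')$.

Put $s=g_1-g_6$. The rotation matrix with angle $\frac\pi2(g_2-g_5)$ conjugates $x_0\oplus sx_1$ onto $x_1\oplus sx_0$. Indeed, over the spectrum of $h$, it exchanges the two entries wherever $x_0\neq x_1$, and it is trivial wherever $s\neq1$. So it remains to prove that
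\[
z\oplus y\approx_{\mathrm u}z\oplus0\quad\text{for}~z\in\{x_0,x_1\}~\text{and}~y\in\{sx_0,sx_1\}.
\]

The element $e=g_0-g_7\in I_\omega\cap A'$ satisfies $ey=y$ and $eI=0$, and hence $eP=e$. Fix $N\in\IN$ and put $t_j=1-j/N$. We claim that there are $v_1,\dots,v_N\in I_\omega\cap A'$ with
\begin{equation} \label{eq:v}
v_j^*v_j=e,\qquad v_i^*v_j=0~\text{ for }i\neq j,\qquad zv_j=t_jv_jy.
\end{equation}
Suppose that $v_1,\dots,v_{j-1}$ have been found. The formula $\dot a\otimes f\mapsto ef(t_jy)a$ defines a c.p.c.\ map $B\otimes C([0,1])\to(PIP)_\omega$. Lift it to a sequence of c.p.c.\ maps into $PIP$. Embed $B\otimes C([0,1])$ into $B$ by $b\otimes f\mapsto\beta_n(b\otimes f(K))$. By nuclearity and Arveson's theorem, the $n$-th lift approximately extends along this embedding to a c.p.c.\ map $B\to PIP$. Apply \ref{absorb} at each index $n$, including in the finite sets the representatives in $I$ of $h^2$ and of $v_iv_i^*$ for $i<j$. We obtain $v_j\in I_\omega$ with $hv_j=0$, $v_i^*v_j=0$ for $i<j$, and
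\[
v_j^*\kappa^lav_j=e(t_jy)^la\quad\text{for}~a\in A,\ l=0,1,2.
\]
Expanding $\xi^*\xi$ for $\xi=av_j-v_ja$ and for $\xi=\kappa v_j-t_jv_jy$ gives zero. Finally, $hv_j=0$ implies $zv_j=\kappa v_j$. This proves \eqref{eq:v}.

Consider
\[
V=\begin{pmatrix}0&v_1&\cdots&v_N\\ e^{1/2}&0&\cdots&0\end{pmatrix},\qquad
\begin{aligned}S&=\diag(1,t_1,\dots,t_N),\\ S'&=\diag(0,t_1,\dots,t_N).\end{aligned}
\]
Then $V^*V=e\otimes1$, $(z\oplus y)V=V(y\otimes S)$ and $(z\oplus0)V=V(y\otimes S')$. Choose a continuous path $u:[0,1]\to U(N+1)$ with $u=1$ near $0$, such that $u(1)$ is a permutation matrix with $u(1)Su(1)^*=_{1/N}S'$. Let $V=We^{1/2}$ be the polar decomposition in the bidual. Then
\[
U=1+Ve^{-1}(u(e)-1)V^*=1-WW^*+Wu(e)W^*
\]
is a unitary in $M_2(A_\omega\cap A')$. The elements $z\oplus y$ and $z\oplus0$ commute with $WW^*$ and agree on its complement. On its range, they are given by $W(y\otimes S)W^*$ and $W(y\otimes S')W^*$. As $ey=y$, we conclude that $U(z\oplus y)U^*=_{1/N}z\oplus0$.
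\end{proof}


\section{Iterated extensions have small nuclear dimension}

\noindent
We can now put the layers together. A \emph{composition series} of $A$ is an increasing family of ideals $(I_\alpha)_{\alpha\leq\rho}$, indexed by ordinals, with $I_0=0$, $I_\rho=A$, and $I_\alpha=\overline{\bigcup_{\beta<\alpha}I_\beta}$ at limit ordinals. Its subquotients are the algebras $I_{\alpha+1}/I_\alpha$. For a single layer, we use the known result:

\begin{theorem}[see {\cite{BGSW, CETWW, CE, OAI}}] \label{known}
Every separable, nuclear, $\CZ$-stable \cstar-algebra has nuclear dimension at most one.
\end{theorem}

This is \cite[Theorem A]{BGSW} for strongly purely infinite algebras, and it is proved in \cite{CETWW, CE} for simple algebras. The preprint \cite{OAI} is needed only for subquotients that are of neither kind. In particular, none of the three corollaries below depends on it.

\begin{theorem} \label{main}
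Let $A$ be a separable, nuclear \cstar-algebra and let $d\geq0$. Suppose that $A$ has a composition series in which each subquotient is $\CZ$-stable or has decomposition rank at most $d$. Then $\dimnuc A\leq d+1$.

In particular, if each subquotient is strongly purely infinite, $\CZ$-stable or AF, then $\dimnuc A=1$ unless $A$ is AF.
\end{theorem}
\begin{proof}
We show $\delta(I_\alpha)\leq d$ by transfinite induction. Limit ordinals are covered by \ref{delta facts}(3). Let $B=I_{\alpha+1}/I_\alpha$. If $\dr B\leq d$, apply \ref{dr}. If $B$ is $\CZ$-stable, then $\delta(B)=0$ by \ref{known} and \ref{delta facts}(4), and we apply \ref{sum}. Hence $\dimnuc A\leq\delta(A)+1\leq d+1$ by \ref{delta facts}(2).

For the last statement, separable, nuclear, strongly purely infinite algebras are $\CO_\infty$-stable and hence $\CZ$-stable. Moreover, the AF algebras are exactly the separable algebras of nuclear dimension zero, or equivalently of decomposition rank zero.
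\end{proof}

\begin{cor}
Let $A$ be a separable \cstar-algebra such that every non-zero quotient contains a non-zero simple ideal. For example, $A$ might have finitely many ideals. Then $\dimnuc A\in\{0,1,\infty\}$.
\end{cor}
\begin{proof}
The algebra $A$ has a composition series with simple subquotients. If $\dimnuc A<\infty$, then these have finite nuclear dimension, so each is elementary or $\CZ$-stable by \cite{Win, Tik}. Apply \ref{main} with $d=0$.
\end{proof}

Recall that a type~I algebra has a composition series with continuous trace subquotients \cite[6.2.11]{Ped}.

\begin{cor}
Let $I$ be an ideal in a separable \cstar-algebra $A$ such that $A/I$ is of type~I. Let $X_\alpha$ be the spectra of the subquotients in any such composition series of $A/I$. Then
\[
\dimnuc A=\max\Big\{\dimnuc I,\ \sup_\alpha\dim X_\alpha\Big\}.
\]
For $I=0$, this computes the nuclear dimension of every separable type~I \cstar-algebra.
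\end{cor}
\begin{proof}
For a separable continuous trace algebra, both $\dr$ and $\dimnuc$ equal the covering dimension of the spectrum \cite{KW, WZ10}. This gives the lower bound. If the right-hand side is finite, then $A$ is nuclear, and the upper bound follows from \ref{dr} by transfinite induction.
\end{proof}

\begin{cor} \label{graphs}
For every countable directed graph $E$, we have $\dimnuc\Cs(E)\leq1$.
\end{cor}
\begin{proof}
Our convention is $s_e^*s_e=p_{r(e)}$. Every graph \cstar-algebra is an inductive limit of \cstar-algebras of finite graphs (see \cite[Section 1]{RS} and \cite{EFS}). So we assume that $E$ is finite, and use induction on the number of vertices.

Choose a strongly connected component $C$, possibly a single vertex without loops, that receives no edges from the set $H$ of the remaining vertices. Then $H$ is hereditary. By \cite[4.1]{BPRS}, the ideal $I$ generated by the $p_v$ with $v\in H$ is Morita equivalent to the \cstar-algebra of the subgraph on $H$. Hence $\dimnuc I\leq1$. Let $B=\Cs(E)/I$. If $C$ contains no edge, then $B$ is $0$ or $\IC$. Otherwise, $B$ is the \cstar-algebra of the subgraph on $C$. This is $M_n(C(\IT))$ if $C$ is a single cycle, and a unital Kirchberg algebra if not. In all but the last case we have $\dr B\leq1$, and \ref{dr} applies.

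In the last case, we verify (L) for $P=\sum_{v\in C}p_v$, so that \ref{large} applies. Let $P_n=\sum_\mu s_\mu s_\mu^*\leq P$, where $\mu$ runs over the paths of length $n$ inside $C$. Every $v\in C$ is the range of such a path $\mu_v$. The element $\sum_vs_{\mu_v}$ shows that $P\precsim P_n$. The ideal $I$ is the closed span of the elements $s_\alpha s_\beta^*$ with $r(\alpha)=r(\beta)\in H$, and $s_\beta^*P_n=0$ for $n\geq|\beta|$. Thus $yP_n\to0$ for all $y\in I$.

Now let $a\in\Cs(E)_+\setminus I$. Since $B$ is simple and purely infinite, we have $x^*ax-P\in I$ for some $x\in\Cs(E)$. Then $\|P_nx^*axP_n-P_n\|\to0$, and so $P\precsim P_n\precsim a$ for large $n$.
\end{proof}

\begin{rem} \label{final remark}
The bound in \ref{main} is optimal for $d=0$. For $d\geq1$, we do not know whether $d+1$ can always be replaced by $d$. By \ref{dr}, \ref{rr0} and \ref{large}, it can if at each step that adds a $\CZ$-stable subquotient, either the preceding ideal has real rank zero or the extension is unital and satisfies (L).

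Likewise, the formula $\dimnuc A=\max\{\dimnuc I,\dimnuc B\}$ is not proved here for all extensions. By \ref{dr}, \ref{rr0} and \ref{sum}, a separable counterexample must have an ideal that is not of real rank zero and a quotient with $\dimnuc B<\dr B$. Its nuclear dimension can exceed the maximum by at most $\min\{\dimnuc I,\dimnuc B\}$.
\end{rem}


\end{document}
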